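\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
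\DeclareMathOperator{\rk}{rk}

\title[Automorphisms of threefolds]{Automorphisms of projective threefolds and Kawaguchi--Silverman Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kawaguchi--Silverman Conjecture for every automorphism of a smooth projective threefold over $\Qb$, except those preserving a codimension one distribution of a particular numerical type. It follows that the conjecture holds for all surjective endomorphisms of smooth threefolds with pseudo-effective anti-canonical class, and that Vojta's conjecture implies it for all surjective endomorphisms of all smooth projective threefolds.
\end{abstract}

\maketitle

\section{Introduction}

All varieties below are defined over $\Qb\subset\C$ or over $\C$. The principal results are Theorem \ref{main} and Corollary \ref{cor}. They rest on Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}.

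\subsection{Kawaguchi--Silverman Conjecture (KSC) and the main theorem}
\hfill

Let $f$ be a surjective endomorphism of a smooth projective variety $X$ over $\Qb$, let $H$ be a very ample divisor and let $h_H\ge1$ be an associated height. We write $d_i(f)$ for the dynamical degrees of $f$ and
$$a_f(x)=\lim_{n\to\infty}h_H(f^n(x))^{1/n}$$
for the arithmetic degree of $x\in X(\Qb)$. The limit exists and is at most $d_1(f)$ (\cite{KS16a}, \cite{KS16b}).

\begin{conjecture}[KSC, \cite{KS16b}]
If the forward orbit of $x$ is Zariski dense in $X$, then $a_f(x)=d_1(f)$.
\end{conjecture}

In dimension three, Meng and Zhang \cite{MZ23} settled the endomorphisms of degree at least two, so the problem is about automorphisms. For these, KSC is known when $q(X)>0$ (Chen--Lin--Oguiso \cite{CLO22}) and when $d_1(f)>d_2(f)$ (Song--Xie--Yang \cite{SXY25}). Oguiso \cite{Og24}, following Lesieutre--Satriano \cite{LS21}, treated varieties of Ueno type and Calabi--Yau threefolds with a $c_2$-contraction. Reduction to lower dimension by the minimal model program meets two obstacles: semi-ampleness on Calabi--Yau threefolds \cite{LS21}, and flipping curves with infinite orbit \cite{Le18}. Our method does not run the minimal model program.

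Suppose that $\dim X=3$, $f\in\Aut(X)$ and $d_1(f)=d_2(f)=\lambda>1$. Up to scaling there are unique non-zero nef classes $D_\pm\in N^1(X)_\R$ with $f^*D_\pm=\lambda^{\pm1}D_\pm$. We call
$$\gamma:=D_+.D_-$$
the {\it neutral class}. It is a non-zero, $f$-invariant, movable curve class. Unless another polarization is named, degrees and slopes $\mu_{\max}$, $\mu_{\min}$ of sheaves refer to $\gamma$ (see \cite{GKP16}).

\begin{definition}\label{def}
An automorphism $f$ of a smooth projective threefold $X$ is {\it of Pfaff type} if $q(X)=0$, $d_1(f)=d_2(f)>1$, and there is an $f$-invariant invertible subsheaf $M\subset\Omega^1_X$ such that
$$0<K_X.\gamma\le 2M.\gamma .$$
\end{definition}

\begin{theorem}\label{main}
Let $X$ be a smooth projective threefold over $\Qb$. Then KSC holds for every $f\in\Aut(X)$ which is not of Pfaff type. Moreover, if $(f,x)$ is a counterexample to KSC with $f\in\Aut(X)$, then for some $\epsilon>0$
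$$h_H(f^n(x))=O(n)\quad\text{and}\quad h_{K_X}(f^n(x))\ge\epsilon\, h_H(f^n(x))-O(1).$$
\end{theorem}

Vojta's conjecture for $X$ with empty boundary \cite{Vo87} predicts that, for each number field $F$ and each $\epsilon>0$, one has $h_{K_X}\le\epsilon h_H+O(1)$ on $X(F)$ outside a proper closed subset.

\begin{corollary}\label{cor}
Let $X$ be a smooth projective threefold over $\Qb$. Then KSC holds for all surjective endomorphisms of $X$ in each of the following cases.
\begin{enumerate}
\item $-K_X$ is pseudo-effective, for instance $X$ is any Calabi--Yau threefold.
\item Vojta's conjecture with empty boundary holds for $X$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove KSC unconditionally for automorphisms of Pfaff type. What remains is to exclude Zariski dense orbits of linear height growth for them. We know no automorphism of Pfaff type with any Zariski dense orbit.
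\end{remark}

\subsection{The three ingredients}
\hfill

The essential case is $d_1(f)=d_2(f)$. We divide it according to the sign of $\mu_{\max}(\Omega^1_X)$. In the next three theorems $f$ is an automorphism of a smooth projective threefold $X$.

\begin{theorem}\label{thmA}
Let the base field be $\Qb$. If $q(X)=0$, $d_1(f)=d_2(f)>1$ and $\mu_{\max}(\Omega^1_X)\le0$, then KSC holds for $f$.
\end{theorem}

The proof, in Section \ref{sA}, is an extrapolation in the style of Gel'fond and Schneider along the $p$-adic arc of Bell--Ghioca--Tucker \cite{BGT10}. Positive entropy supplies many auxiliary functions of small height. The slope condition makes the arithmetic cost of differentiating them negligible.

\begin{theorem}\label{thmB}
If $d_1(f)=d_2(f)>1$ and $\mu_{\max}(\Omega^1_X)>0$, then the maximal destabilizing subsheaf $M\subset\Omega^1_X$ has rank one and $K_X.\gamma\le2M.\gamma$.
\end{theorem}

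For a family of abelian surfaces over a curve with a fiberwise action, this is an Arakelov inequality, but no fibration is assumed here. The proof, in Section \ref{sB}, plays Simpson's Higgs bundle $\Omega^1_X\oplus\sO_X$ \cite{Si88} against the Lyapunov exponents of $f$, through an inequality of Chern--Lu type.

\begin{theorem}\label{thmC}
If $d_1(f)\ne d_2(f)$, then there is a generically finite surjective morphism $Y\to X$ from a smooth projective threefold with $q(Y)>0$ such that $f$ lifts to an automorphism of $Y$.
\end{theorem}

This is shown in Section \ref{sC}. The use of a nef and big sum of eigenclasses and of the Hodge index theorem there follows ideas of Nakayama and Zhang (see \cite{NZ10}); big sums of generalized eigenclasses also underlie \cite{SXY25}. Section \ref{sD} assembles the pieces.

\section{Preliminaries}

Throughout, $H_n:=(f^n)^*H$ and $x_n:=f^n(x)$. The letters $c$, $C$ denote positive constants which may change from line to line.

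\subsection{Brief review of known results}
\hfill

KSC for automorphisms is insensitive to passing to an iterate or to an equivariant generically finite cover. We shall use the following facts.

\begin{theorem}\label{known}
Let $f$ be an automorphism of a smooth projective threefold $X$ over $\Qb$.
\begin{enumerate}
\item KSC holds for $f$ if $q(X)>0$ \cite{CLO22}.
\item A Zariski dense orbit meets each proper closed subset in a finite set \cite{BGT10}.
\item If $f$ descends to a birational map $g$ of a curve or a surface under a dominant rational map, then $d_1(f)=d_2(f)$. If the base has dimension two or three, then $d_1(f)=d_1(g)$ \cite{DN11}.
\item KSC holds for automorphisms of projective surfaces \cite{Ka08}. By {\rm (2)} and {\rm (3)}, it therefore holds for $f$ if $f$ descends to an automorphism of a projective surface under a dominant rational map.
\end{enumerate}
\end{theorem}

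\subsection{The neutral class}
\hfill

In this subsection $d_1(f)=d_2(f)=\lambda>1$. Since $\lambda^2>d_2(f)$, the number $\lambda$ is a simple eigenvalue of $f^*$ on $N^1(X)_\R$ and the only one of maximal modulus \cite{Tr14}. The same is true for $f^{-1}$. We normalize $D_\pm=\lim\lambda^{-k}H_{\pm k}$ and put $D=D_++D_-$. Comparing eigenvalues gives $D_\pm^2\equiv0$, so
$$D^2=2\gamma,\qquad D.\gamma=0.$$
The Hodge index theorem gives $H.\gamma>0$.

\begin{lemma}\label{hodge}
\begin{enumerate}
\item If $B\neq0$ is an $f$-invariant class with $B.\gamma=0$, then $B^2.H<0$.
\item $f^*$ is the identity on its generalized eigenspace $W$ for the eigenvalue $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the $D_\mp$-component of $H$ contributes to $B.D_\pm.H$, so $B.D.H=0$. As $D^2.H>0$, the Hodge index theorem gives (1).

Let $N=\log(f^*|_W)$, and suppose that $N^k\ne0=N^{k+1}$ with $k\ge1$. Choose $0\ne B\in N^kW$. Then $B$ is invariant and $B.\gamma=0$. Complete $N$ to an $\mathfrak{sl}_2$-triple in which it raises weights. The weights of $W$ lie in $[-k,k]$, and $B$ has weight $k$. The cubic form on $W$ is annihilated by $N$, so it vanishes on triples of positive total weight. Hence $B^2.W=0$, and so $B^2.H=0$. This contradicts (1).
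\end{proof}

The next lemma turns positivity on $\gamma$ into sections. For $E=\sO_X$ it says that $B+sD$ is big for $s\gg0$ whenever $B.\gamma>0$.

\begin{lemma}\label{sections}
Let $E$ be a vector bundle on $X$ and let $B\in N^1(X)_\R$ satisfy $\mu_{\min}(E)+B.\gamma>0$. Then there are $s>0$, $m\ge1$ and a line bundle $G$ with the following properties. The class $B+sD-G/m$ is ample, and for general $y\in X$ the global sections of $\Sym^mE\otimes G$ have no common zero on $E_y^*\setminus\{0\}$.
\end{lemma}

\begin{proof}
We work over $\C$. Fix $\epsilon>0$ and a $\Q$-divisor $B'$ such that $B-B'-3\epsilon H$ is ample and $\mu_{\min}(E)+B'.\gamma>0$. For large $s$ choose a $\Q$-divisor $L$ such that $L-sD-\epsilon H$ and $sD+2\epsilon H-L$ are ample. Constants below do not depend on $s$.

The class $L^2-2s^2\gamma$ is movable of size $O(s)$. So the minimal slope of the $\Q$-twist $E\langle B'\rangle$ with respect to $L^2$ is at least $cs^2$. Let $k\gg0$, let $\Sigma\in|kL|$ be very general, and let $Z\subset\Sigma$ be a very general curve cut out by $|kL|$. Let $m=k\ell$ be large and divisible. Put $S=\Sym^mE\otimes\sO(mB')$ and $R=\rk S$. By the Mehta--Ramanathan theorem, all slopes of $S|_Z$ are at least $cmk^2s^2$.

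Let $\sS\subset S$ be the saturated subsheaf such that $\sS(\ell\Sigma)$ is generically generated by $H^0(S(\ell\Sigma))$, and let $\rho$ be its corank. The numbers $h^i(S)$, $\ell h^0(S|_\Sigma)$ and $\ell|\chi(S|_\Sigma)|$ are at most $Csm^3R$. Restricting to $\Sigma$ and then to $Z$, we get
$$h^0(S(\ell\Sigma))=h^0(\sS(\ell\Sigma))\le\sum_{1\le j\le i\le\ell}h^0(\sS(j\Sigma)|_Z)+Csm^3R.$$
By the slope bound and Serre duality, $H^1(S(j\Sigma)|_Z)$ and $H^2(S(j\Sigma)|_\Sigma)$ vanish for $j\ge0$. Thus $h^2(S(\ell\Sigma))\le h^2(S)$, and computing the Euler characteristic by the same exact sequences gives
$$h^0(S(\ell\Sigma))\ge\sum_{1\le j\le i\le\ell}h^0(S(j\Sigma)|_Z)-Csm^3R.$$
The sections of $S(j\Sigma)|_Z$ take arbitrary values at any $\lfloor cmk^2s^2/2\rfloor$ distinct points. Hence corresponding terms of the two sums differ by at least $\rho$ times this number. It follows that $\rho m^3s^2\le Csm^3R$, that is, $\rho\le CR/s$.

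Choose $a$ such that $\mathcal{E}nd(E)(aH)$ is globally generated, and put $\eta=\epsilon/a$. We may assume $\eta<1$. Vanishing to order at least $\eta m$ at a point of $E_y^*\setminus\{0\}$ imposes at least $cR$ conditions on forms of degree $m$. So, for $s$ large and $y$ general, at each such point some section of $S(mL)$ vanishes to order less than $\eta m$. Let sections of $\mathcal{E}nd(E)(aH)$ act on $\Sym^mE$ as derivations, $\lfloor\eta m\rfloor$ times in succession. This removes all common zeros over $y$, and $G=m(B'+L)+\lfloor\eta m\rfloor aH$ has the required properties.
\end{proof}

\begin{lemma}\label{linear}
Assume that $q(X)=0$ and that $x\in X(\Qb)$ has a Zariski dense orbit with $a_f(x)<\lambda$. Then $h_D(x_n)=O(1)$ and $h_H(x_n)=O(n)$ as $n\to\infty$. Moreover, $h_B(x_n)$ is bounded below whenever $B.\gamma>0$.
\end{lemma}

\begin{proof}
Since $q(X)=0$, each class in $N^1(X)_\R$ has a height, well defined up to $O(1)$. The classes $D_\pm$ have canonical heights satisfying $\hat h_\pm(x_n)=\lambda^{\pm n}\hat h_\pm(x)$. As $a_f(x)<\lambda$, we have $\hat h_+(x)=0$, so $h_D(x_n)=O(1)$. The last assertion follows from the bigness of $B+sD$ and Theorem \ref{known} (2).

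Let $A$ be the component of $H$ in $W$. Then $A.\gamma=H.\gamma$, and $f^*A=A$ by Lemma \ref{hodge}, so $h_A(x_n)=O(n)$. Now apply the last assertion to $B=2A-H$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sA}

Suppose that $x$ has a Zariski dense orbit and $a_f(x)<\lambda$. Choose a number field $F$ and a finite set of places $S$, containing the archimedean ones, such that $X$, $H$, $f^{\pm1}$, $x$ have a smooth projective model over the $S$-integers. Fix a place $\mathfrak p\notin S$ above a large prime $p$.

We replace $f$ by an iterate so that two conditions hold. First, $1$ is the only root of unity among the eigenvalues of $f^*$. Second, by \cite{BGT10}, all $x_n$ lie in one residue disc at $\mathfrak p$, and in its coordinates
\begin{equation}\label{arc}
x_n=\phi(pn)\qquad(n\ge0)
\end{equation}
for a triple $\phi$ of power series with coefficients in $\mathfrak p\sO_{F_{\mathfrak p}}$.

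We begin with a zero estimate.

\begin{lemma}\label{zero}
There is a constant $c_0$ such that, if a reduced divisor $Y$ of degree at most $t$ $(t\ge2)$ contains $x_0,\dots,x_N$, then $N\le t^{c_0}$.
\end{lemma}

\begin{proof}
The points $x_n$ are distinct and lie on no proper periodic subvariety.

Let $\Sigma$ be a non-periodic component of $Y$ with invariant numerical class. As $q(X)=0$, some system $|j\Sigma|$ is $f$-invariant and of positive dimension. The orbit avoids its base locus, and $f$ acts linearly on the image of the associated map. By Theorem \ref{known} (3) this image is a curve. The $x_n$ have distinct images and $\Sigma$ is mapped to a point, so $\Sigma$ contains at most one $x_n$. Thus a run of at least $N/(t+1)-1$ consecutive points lies on the union $Y'$ of the components with non-invariant class.

Let $\Sigma$ be a component of $Y'$. Then $u=[f(\Sigma)]-[\Sigma]$ is a non-zero integral vector of norm $O(t)$. By Lemma \ref{hodge} (2) it lies in the rational invariant subspace on which no eigenvalue is a root of unity. Its component for the eigenvalues of $f_*$ of modulus $>1$ is non-zero by Kronecker's theorem, and has norm at least $t^{-C}$ by Liouville's inequality. Hence there is $\ell=O(\log t)$ such that the surfaces $\Sigma,f(\Sigma),\dots,f^\ell(\Sigma)$ cannot all have degree at most $t$. Therefore
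$$V=\bigcap_{j=0}^\ell f^{-j}(Y')$$
has dimension at most one. It is cut out by hypersurfaces of degree at most $t^C$, so by B\'ezout's theorem the sum of the degrees of its components is at most $t^C$.

Let $V_0$ consist of the isolated points of $V$ and of the points of $f(Z)\cap V$, where $Z$ runs over the curves in $V$ with $f(Z)\not\subset V$. Then $|V_0|\le t^C$. A curve through $x_n$ is not periodic, so any $t^C$ consecutive orbit points in $V$ include a point of $V_0$. Thus a run of consecutive orbit points in $V$ has length at most $t^C$, and the lemma follows.
\end{proof}

We use the norms given by the model at places outside $S$, and fixed continuous norms at places in $S$, normalized for the product formula. If a section of a metrized line bundle $L$ over $F$ vanishes to order exactly $a$ at $x_n$, its leading jet is a non-zero element $J\in\Sym^a\Omega^1_{x_n}\otimes L_{x_n}$.

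\begin{lemma}\label{liouville}
For each $\delta>0$ there is $C_\delta$, independent of $L$, $a$ and $n$, such that
$$\sum_v\log\|J\|_v\ge-h_L(x_n)-a(\delta n+C_\delta).$$
\end{lemma}

\begin{proof}
By assumption $\mu_{\min}(T_X)\ge0$. Apply Lemma \ref{sections} to $T_X$ and $B=\delta'H$ with $\delta'$ small. By Lemma \ref{linear}, $h_G(x_n)\le m\delta n+O(1)$. For all but finitely many $n$, each non-zero covector $\xi$ at $x_n$ pairs non-trivially with one of finitely many fixed sections of $\Sym^mT_X\otimes G$. The product formula then gives
$$\sum_v\log\|\xi\|_v\ge-\delta n-C_\delta.$$
After enlarging $C_\delta$ this holds for every $n$. By Mahler's transference theorem, $T_{x_n}$ has an $F$-basis $w_1,w_2,w_3$ with $\sum_v\log\|w_i\|_v\le\delta n+C_\delta$. Apply the product formula to a non-zero coefficient of the polynomial $J(z_1w_1+z_2w_2+z_3w_3)$.
\end{proof}

Fix sections $s_0,\dots,s_3$ of $H$ defining a finite map to $\P^3$, and a pencil $t_0,t_1$ of sections of $H$ without fixed components, all integral on the model. The image of
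$$(s,(f^N)^*t):X\dashrightarrow\P^3\times\P^1$$
is a hypersurface whose degree in the first set of variables is at least $(H^2.H_N)/H^3\ge c\lambda^N$. Given a large integer $k$, let $N=O(\log k)$ be minimal with $c\lambda^N>k$. Each non-zero form $P$ of bidegree $(k,k)$ over $F$ then gives a non-zero section
$$\sigma=P(s,(f^N)^*t)\in H^0(X,L),\qquad L=kH+kH_N.$$
Here $L.H^2\le Ck^2$ and $h_L(x_n)\le Ck(n+N)$. Let $a_n$ be the order of vanishing of $\sigma$ at $x_n$, and let $h(P)$ be the height of the coefficient vector of $P$.

\begin{lemma}\label{schwarz}
There is $c_1>0$, independent of $\delta$, $k$ and $P$, such that for all $n\ge0$
$$c_1\sum_{j\ge0}\max(a_j-a_n,0)\le h(P)+Ck(n+N)+a_n(\delta n+C_\delta+CN).$$
\end{lemma}

\begin{proof}
Let $J$ be the leading jet of $\sigma$ at $x_n$. For $v\notin S$ we have $\|J\|_v\le\|P\|_v$. For $v\in S$, the map $f^N$ sends balls of radius $C^{-N}$ into fixed charts, so Cauchy's inequality gives $\|J\|_v\le C^{k+Na_n}\|P\|_v$.

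At $\mathfrak p$, take a divided derivative of $\sigma$ of order $a_n$ and compose it with the arc \eqref{arc}. The result is a power series with coefficients bounded by $\|P\|_{\mathfrak p}$, and it vanishes at $pj$ to order at least $a_j-a_n$. Its value at $pn$ is therefore at most $\|P\|_{\mathfrak p}\prod_j|p|_{\mathfrak p}^{\max(a_j-a_n,0)}$. Combine these bounds with Lemma \ref{liouville}.
\end{proof}

{\it Completion of the proof of Theorem \ref{thmA}.}
Fix an integer $R\ge2$ with $\log_2R>32c_0$, put $\delta=c_1/(2R)$, and let $k\to\infty$. Put
$$m=\lfloor k^{9/8}\rfloor,\qquad T=\lfloor k^{1/2}\rfloor.$$
Requiring $a_n\ge m$ for $0\le n<T$ imposes at most $Tm^3\le k^{31/8}$ linear equations on the coefficients of $P$, of which there are at least $k^4/6$.

To bound these equations, dehomogenize by projective coordinates which do not vanish at $x_n$ and $x_{n+N}$, and take three affine coordinates as local parameters at $x_n$. The resulting functions $s_i$ and $t_i\circ f^N$ are analytic and bounded by some $B_v\ge1$ on $v$-adic polydiscs of radii $r_v\le1$, where
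$$\sum_v\log(B_v/r_v)\le C\big(h_H(x_n)+h_H(x_{n+N})+N\big)=O(T).$$
So the equations have height $O(mT)$. Siegel's lemma yields a solution $P\ne0$ with $h(P)=o(mT)$.

Put $m_i=2^{-i}m$ and $T_i=R^iT$, so that $m_iT_i\ge mT$. Assume that $m_i\ge k^{17/16}$ and that $a_j\ge m_i$ for all $j<T_i$. If $a_n<m_{i+1}$ for some $n<T_{i+1}$, then Lemma \ref{schwarz} gives
$$\frac{c_1}2m_iT_i\le\frac{\delta R}2m_iT_i+o(m_iT_i)=\Big(\frac{c_1}4+o(1)\Big)m_iT_i,$$
uniformly in $i$. This is impossible for large $k$. By induction, $\sigma$ vanishes at the first $ck^{(\log_2R)/16}$ points of the orbit. Lemma \ref{zero} allows only $O(k^{2c_0})$ such points. This contradiction proves Theorem \ref{thmA}. \qed

\section{Proof of Theorem \ref{thmB}}\label{sB}

We work over $\C$. Let $\Pi$ be the Harder--Narasimhan polygon of $\Omega^1_X$. Put $\kappa=\max_j\Pi(j)/(j+1)>0$, and let $r$ be the least integer at which the maximum is attained. Then $r$ is a vertex of $\Pi$. The corresponding $f$-invariant subsheaf $\sA\subset\Omega^1_X$ satisfies, for some $0\le\kappa'<\kappa$,
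\begin{equation}\label{gap}
\frac{\deg\sA}{r+1}=\kappa<\mu_{\min}(\sA),\qquad
\frac{\deg\sA'}{\rk\sA'+1}\le\kappa'\quad(\sA'\subset\sA,\ \rk\sA'<r).
\end{equation}
If $r=1$, then $M=\sA$ and $K_X.\gamma/4\le\kappa=M.\gamma/2$, as claimed. We assume $r\ge2$ and derive a contradiction.

After an equivariant blow up, we may assume that $\sA$ is an $f$-equivariant vector bundle with an equivariant injection of sheaves into $\Omega^1_X$. The neutral class pulls back, so \eqref{gap} is preserved. Put $Q=\sA^*$. Let $\vartheta:T_X\to Q$ be the dual map and $df_Q$ the action of $f$ on $Q$. Fix a Hermitian metric $h_0$ on $\sA$, and give $Q$ the dual metric. Let $\eta$ be the semi-positive $(1,1)$-form $|\vartheta(\cdot)|^2$, and let $\Theta$ be the Chern form of $\det\sA$.

\subsection{An invariant measure}
\hfill

Let $\omega_0$ be the Fubini--Study form of $H$, and put
$$\tau_k^\pm=\lambda^{-k}(f^{\pm k})^*\omega_0,\qquad \Gamma_k=\tau_k^+\wedge\tau_k^-.$$
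By the construction of the Green currents (see \cite{DS05}), the forms $\tau_k^\pm$ have uniformly H\"older local potentials. These converge uniformly to potentials of closed positive currents $T_\pm$ in the classes $D_\pm$, and $f^*T_\pm=\lambda^{\pm1}T_\pm$. Put $T=T_++T_-$. The forms $\Gamma_k$ converge to the $f$-invariant current $\Gamma=T_+\wedge T_-$, which has no mass on proper subvarieties. We consider the positive measure $\nu=\eta\wedge\Gamma$.

Let $t\ge0$ satisfy $t\deg\sA<\mu_{\min}(\sA)$. Apply Lemma \ref{sections} to $\sA$ and $B=-tc_1(\sA)$, and write $s_0$ for the number $s$ there. Give $G$ a continuous metric with curvature $m(-t\Theta+s_0T-\omega')$, where $\omega'$ is a K\"ahler form. Let $\sigma=(\sigma_i)$ be a basis of $H^0(\Sym^m\sA\otimes G)$. The function
$$\Psi_t(w)=\Big(\sum_i|\sigma_i(w)|^2\Big)^{1/m}\qquad(w\in Q)$$
is continuous and homogeneous of degree two, and
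$$dd^c\log\Psi_t\ge t\Theta-s_0T+\omega'.$$
Its minimum $b_t(y)$ on the unit sphere of $Q_y$ is continuous in $y$, and is positive on a Zariski open set.

\begin{lemma}\label{measure}
There is a finite $f$-invariant measure $\mm$ equivalent to $\nu$. At $\mm$-almost every point, $df$ has a positive and a negative Lyapunov exponent.
\end{lemma}

\begin{proof}
Let $Z=f^{-k}(\Sigma)\cap f^k(\Sigma')$ with $\Sigma,\Sigma'\in|H|$ general. By adjunction,
$$2g(Z)-2=H_k.H_{-k}.(K_X+H_k+H_{-k})=O(\lambda^{2k}),$$
whereas $D.Z=O(\lambda^k)$. The pseudo-metrics $\psi_n=\Psi_0(df_Q^n\vartheta(\cdot))$ on $Z$ satisfy $dd^c\log\psi_n\ge c\psi_n-s_0\lambda^NT$ for $|n|\le N$. So does their maximum. Integrating over $Z$ gives
$$\int_Z\max_{|n|\le N}\psi_n\le C\lambda^{2k}+C\lambda^{N+k}.$$
The average of the currents $[Z]$ is $\lambda^{2k}\Gamma_k$. Letting $k\to\infty$, we obtain for each continuous partition of unity $(\varphi_n)_{|n|\le N}$
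$$\sum_{|n|\le N}\int\varphi_n\,(f^n)^*(b_0\eta)\wedge\Gamma\le C,$$
with $C$ independent of $N$. Hence $\mm=\sup_{n\in\Z}(f^n)^*(b_0\nu)$ is finite. It is invariant, and it is equivalent to $\nu$ because each term is.

Fix $0<\delta<(\log\lambda)/4$ and put $r_n=e^{-\delta n}$. By Pesin theory, almost every point $y$ with no positive exponent has the following property: for all large $n$, the image $f^n(B(y,r_n))$ lies in a small coordinate ball. Then $T_+=\lambda^{-n}(f^n)^*T_+$ has a potential of size $O(\lambda^{-n})$ on $B(y,r_n)$. The Chern--Levine--Nirenberg inequality gives $\nu(B(y,r_n/2))\le C\lambda^{-n}r_n^2$. For a given $n$, the points with this property are covered by $Cr_n^{-6}$ such balls, of total measure at most $C\lambda^{-n}e^{4\delta n}$. This tends to zero, so there is a positive exponent almost everywhere. The same argument applies to $f^{-1}$ and $T_-$.
\end{proof}

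\subsection{Almost flat metrics along $\Gamma$}
\hfill

Fix a large $s$ and a K\"ahler form $\beta$ in the class $sD+H$. Put
$$\omega=\omega_k:=\beta+s(\tau_k^++\tau_k^-).$$
Then $\omega\ge\beta$, $\omega^2\ge2s^2\Gamma_k$ and $[\omega_k]\to2sD+H$. The forms $\omega_k$ may degenerate as $k\to\infty$, so we need a uniform estimate.

\begin{lemma}\label{moser}
If $u$ is smooth and $\Delta_\omega u\ge-1$, then $\sup u\le a+C$. Here $a$ is a median of $u$ with respect to $\beta^3$, and $C$ may depend on $s$ but not on $k$.
\end{lemma}

\begin{proof}
Smoothing the H\"older potentials, we can write $\omega=\theta+dd^c\varphi$ with $|\varphi|\le\epsilon$ and $\pm\theta\le C\epsilon^{-N}\beta$, for any $0<\epsilon<1$. Let $w$ be a Lipschitz function and let $R$ be one of $\omega^2$, $\omega\wedge\beta$, $\beta^2$. Put
$$J=\int w^2\omega\wedge R,\quad J_0=\int w^2\beta\wedge R,\quad I=\int w^2d\varphi\wedge d^c\varphi\wedge R,\quad \mathsf E=\int dw\wedge d^cw\wedge\omega^2.$$
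Integration by parts gives
$$J\le2\sqrt{I\mathsf E}+C\epsilon^{-N}J_0,\qquad I\le\epsilon(J+C\epsilon^{-N}J_0)+2\epsilon\sqrt{I\mathsf E}.$$
Hence $J\le C\epsilon\mathsf E+C\epsilon^{-N}J_0$. Use this for the three choices of $R$, with suitable powers of $\epsilon$, and then use the Nash inequality for $\beta$. With a new exponent $N$ we get
\begin{equation}\label{nash}
\int w^2\omega^3\le\epsilon\,\mathsf E+C\epsilon^{-N}\Big(\int|w|\,\beta^3\Big)^2.
\end{equation}

Now take $w=\max(u-a,0)$. The hypothesis gives $\mathsf E\le C\int w\,\omega^3$. The Poincar\'e inequality for $\beta$ and \eqref{nash} give $\int w^2\omega^3\le C\mathsf E$. So $w$ is bounded in $L^2(\omega^3)$. Applying \eqref{nash} to $(1+w)^p$ gives $\|1+w\|_{2p}\le(Cp)^{C/p}\|1+w\|_p$ for the measure $\omega^3$. Moser iteration now bounds $\sup w$.
\end{proof}

\begin{lemma}\label{flat}
For each $\epsilon>0$ there is $C_\epsilon$ with the following property. For all large $k$, the bundle $\sA$ has a smooth metric $h$ such that $C_\epsilon^{-1}h_0\le h\le C_\epsilon h_0$ and the curvature of $h$ has the form
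$$\alpha\cdot{\rm id}+P+\Phi.$$
Here $\alpha$ is a closed real form in the class $c_1(\sA)/(r+1)$, the term $P$ satisfies $\langle P(v,\bar v)a,a\rangle_h=|a(v)|^2$ for $a\in\sA$ and $v\in T_X$, and $\int|\Phi\wedge\Gamma_k|_h\le\epsilon$.
\end{lemma}

\begin{proof}
Give $E=\sA\oplus\sO_X$ the Higgs field $\theta:\sA\to\sO_X\otimes\Omega^1_X$. Every non-zero Higgs subsheaf meets $\sO_X$. So by \eqref{gap}, Higgs subsheaves of rank at most $r$ have slope at most $\kappa'$, while $E$ has slope $\kappa$. For large $k$, the classes $[\beta]^2-2s^2\gamma$ and $[\omega]^2-8s^2\gamma$ are movable of size $O(s)$. Hence, for large $s$, the Higgs bundle $E$ is stable for both $\beta$ and $\omega$, with a gap of at least $cs^2$ in the slopes.

By \cite[Theorem 1]{Si88}, $E$ has a Hermitian--Einstein metric $h_E$ with respect to $\omega$. By its uniqueness, $\sA$ and $\sO_X$ are orthogonal. Let $\mathbb F$ be the trace free part of the sum of its Chern curvature and $[\theta,\theta^*]$. The Chern classes of $E$ are $f$-invariant, so the discriminant $\Delta(E)$ satisfies $\Delta(E).D=0$. The Chern--Weil formula \cite[Proposition 3.4]{Si88} gives $\int|\mathbb F|^2\omega^3\le C$ for large $k$, with $C$ independent of $s$. Since $\int\omega^3=O(s^2)$, we obtain $\int|\mathbb F|\,\omega^3\le Cs$, and therefore
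\begin{equation}\label{small}
\int|\mathbb F\wedge\Gamma_k|\le C/s,\qquad\int|\mathbb F\wedge\beta^2|\le Cs.
\end{equation}

We now bound $h_E$ uniformly in $k$, for fixed large $s$. Conformal changes do not affect $\mathbb F$. So we may write $h_E=h_1u_k$, where $h_1$ is a fixed metric and $u_k$ is a positive endomorphism with $\det u_k=1$. As $\omega\ge\beta$, we have $\Delta_\omega\log\tr u_k\ge-C$ by \cite[Lemma 3.1]{Si88}.

Suppose that $\sup\tr u_k\to\infty$ along a subsequence, and put $v_k=u_k/\sup\tr u_k$. Then $0<v_k\le{\rm id}$ and $\det v_k\to0$. By Lemma \ref{moser}, $\tr v_k\ge c$ on a set of half the $\beta$-volume. We run the argument of Uhlenbeck--Yau \cite{UY86} for the fixed form $\beta$, using the Higgs operator $D'$ of $h_1$ as in \cite{Si88}. If $\mathbb F_1$ denotes the analogue of $\mathbb F$ for $h_1$, its basic inequality reads, in the usual normalization,
$$\int|v_k^{-e/2}D'v_k^{e}|^2\beta^3\le\int\tr\big((\mathbb F-\mathbb F_1)v_k^e\big)\wedge\beta^2\qquad(0<e\le1).$$
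Thus the $v_k^e$ are bounded in $W^{1,2}$. Letting $k\to\infty$ and then $e\to0$, a subsequence of ${\rm id}-v_k^e$ converges to the projection onto a Higgs subsheaf $E'$. The bounds on $\tr v_k$ and $\det v_k$ show that $0<\rk E'\le r$. By \eqref{small}, the term containing $\mathbb F$ is at most $Cs$. So the Chern--Weil formula for $E'$ gives $\mu_\beta(E')\ge\mu_\beta(E)-Cs$, with $C$ independent of $s$. This contradicts the gap $cs^2$.

Hence $u_k$ and $u_k^{-1}$ are uniformly bounded. Rescale $h_E$ conformally so that the section $1$ of $\sO_X$ has constant norm, and let $h$ be its restriction to $\sA$. For a suitable value of that constant, the $\sA$-block of $[\theta,\theta^*]$ is $-P$. Let $\Phi$ be the $\sA$-block of $\mathbb F$. The lemma follows from \eqref{small}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thmB}}
\hfill

Since $r\ge2$, \eqref{gap} allows us to choose $t$ with
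$$\frac1{r+1}<t<\frac12,\qquad t\deg\sA<\mu_{\min}(\sA).$$
Let $\sigma$ be the tuple of sections defining $\Psi_t$. Regard $\sigma^{(n)}=(f^n)^*\sigma$ as a tuple of sections of $\Sym^m\sA\otimes(f^n)^*G$, and multiply the pulled back metric of $G$ by $|\det df_Q^n|^{-2mt}$. Because $(f^n)^*\Theta=\Theta+dd^c\log|\det df_Q^n|^2$, the curvature of the new metric is at most $m(-t\Theta+s_0\lambda^{|n|}T)$.

For a metric $h$ on $\sA$ and $n\ge1$, define a semi-positive $(1,1)$-form by
$$\rho_n^h(v,\bar v)=\frac{|\iota_v\sigma^{(n)}|_h^2+|\iota_v\sigma^{(-n)}|_h^2}{|\sigma^{(n)}|_h^2+|\sigma^{(-n)}|_h^2},$$
where $\iota_v$ contracts one factor of a symmetric tensor with $\vartheta(v)$. Take $h$ from Lemma \ref{flat}. Apply the Poincar\'e--Lelong inequality to $\frac1m\log(|\sigma^{(n)}|_h^2+|\sigma^{(-n)}|_h^2)$ and integrate against the closed positive form $\Gamma_k$. This gives
$$0\ge\int(t\Theta-\alpha)\wedge\Gamma_k-s_0\lambda^n\int T\wedge\Gamma_k-\int\rho_n^h\wedge\Gamma_k-\epsilon.$$
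As $k\to\infty$, the first integral tends to $t\deg\sA-\kappa>0$ and the second tends to $D.\gamma=0$. Fix $\epsilon<t\deg\sA-\kappa$. We have $\rho_n^h\le C_\epsilon^{2m}\rho_n^{h_0}$, and $\rho_n^{h_0}$ is bounded and continuous off a proper subvariety. So we may pass to the limit and obtain
\begin{equation}\label{lower}
\int\rho_n^{h_0}\wedge\Gamma\ge c>0\qquad\text{for every }n\ge1.
\end{equation}

We now show that this integral tends to zero. Write
$$\rho_n^{h_0}\wedge\Gamma=(w_ng_n+w_{-n}g_{-n})\,\nu,\qquad w_{\pm n}=\frac{|\sigma^{(\pm n)}|^2}{|\sigma^{(n)}|^2+|\sigma^{(-n)}|^2},$$
where $g_{\pm n}\in[0,1]$ is the density obtained from $\sigma^{(\pm n)}$ alone. Contraction with $v$ replaces one factor $\|df_Q^n\|$ in the size of $\sigma^{(n)}$ by $|df_Q^n\vartheta(v)|$. Hence, with $u=d\nu/d\mm$,
$$g_n\le\frac{C\,(u\circ f^n)}{u\,(b_t\circ f^n)^m\,\|df_Q^n\|^2}\qquad(n\in\Z).$$
Let $\chi_1\ge\dots\ge\chi_r$ be the Lyapunov exponents of $df_Q$. Since $\mm$ is invariant, $g_n\to0$ in measure where $\chi_1>0$, and $g_{-n}\to0$ in measure where $\chi_r<0$. If $r=3$, both conditions hold almost everywhere by Lemma \ref{measure}.

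If $r=2$, at least one of them holds, because $Q$ is generically a quotient of $T_X$. Moreover, in measure,
$$\frac1{2mn}\log\frac{w_n}{w_{-n}}\longrightarrow(1-2t)(\chi_1+\chi_2).$$
Where $\chi_1\le0$ we have $\chi_2<0$, so the limit is negative and $w_n\to0$. Likewise $w_{-n}\to0$ where $\chi_2\ge0$.

In all cases $w_ng_n+w_{-n}g_{-n}\to0$ in $\nu$-measure. By dominated convergence this contradicts \eqref{lower}, and Theorem \ref{thmB} is proved. \qed

\section{Proof of Theorem \ref{thmC}}\label{sC}

Finite \'etale covers descend to $\Qb$, so we may work over $\C$. We may assume that $q(X)=0$. Replacing $f$ by $f^{-1}$ if necessary, we may also assume that $d_1:=d_1(f)<d_2:=d_2(f)$. We use two external results.

\begin{theorem}\label{ext}
\begin{enumerate}
\item {\rm (Jinnouchi \cite[Section 7.2]{Ji25}, \cite{Ji26})} Let $L$ be a nef and big class on $X$. An $L$-stable reflexive sheaf $\sE$ satisfies $\Delta(\sE).L\ge0$. If equality holds, then $\sE$ is projectively flat on the ample locus of $L$.
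\item {\rm (Cadorel--Deng--Yamanoi \cite[Theorem A]{CDY25})} If a smooth quasi-projective variety is special in the sense of Campana, then every complex linear representation of its fundamental group has virtually nilpotent image.
\end{enumerate}
\end{theorem}

Let $N_h\subset N^1(X)_\R$ be the sum of the generalized eigenspaces of $f^*$ for eigenvalues of modulus different from $1$. The null locus of a nef and big class is the complement of its ample locus \cite{ELMNP09}.

\begin{lemma}\label{nefbig}
There is a nef and big class $L\in N_h$ whose null locus $Z$ is $f$-invariant and satisfies $L|_Z\equiv0$.
\end{lemma}

\begin{proof}
Let $L_k$ be the component of $A_k=H_k+H_{-k}$ in $N_h$, so that $A_k-L_k=O(k^C)$. We have $A_k^3\ge cd_2^{2k}$ and $A_k^2.H\le k^C(d_1d_2)^k$. By Siu's inequality, $L_k$ is big for large $k$. Write one of these classes as $L_{k_0}=\epsilon H+E$ with $E$ effective, and put $Z_0=\bigcap_{j\in\Z}f^j({\rm Supp}\,E)$. This is a finite intersection.

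Suppose that $L_k.C_k<0$ for irreducible curves $C_k$ and infinitely many sufficiently divisible $k$. Then $H_{\pm k}.C_k\le k^CH.C_k$. So every limit of $C_k/(H.C_k)$ is orthogonal to $N_h$. For each fixed $j$ it follows that $E.f^j(C_k)<0$ for large $k$. Hence $C_k\subset Z_0$ for large $k$.

Let $V$ be a periodic curve or surface. If $V$ is a curve, or a surface on which the dynamics has zero entropy, then $N_h$ restricts to zero on $V$. Otherwise, on an equivariant resolution of $V$, the class $L_k$ is a positive combination of the two nef eigenclasses. So $L_k|_V$ is either numerically trivial, or nef and big. This contradicts $C_k\subset Z_0$, and hence some $L_k$ is nef and big.

The null loci of $L=\sum_{|j|\le J}(f^j)^*L_k$ decrease with $J$ and stabilize to an invariant set $Z$. The same dichotomy, applied to the components of $Z$, gives $L|_Z\equiv0$.
\end{proof}

Put $U=X\setminus Z$. On a blow up $X'\to X$ which is an isomorphism over $U$, we can write $L=A+E$ with $A$ ample and $E$ effective with support $X'\setminus U=\bigcup E_i$. Then $-E|_E$ is ample. By Grauert's criterion, $E$ can be contracted to finitely many points of a normal complex space.

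Consider the quadratic form $b(\xi,\xi')=\xi.\xi'.L$. It is negative semi-definite on $L^\perp$. We scale $L$ so that $L^3=1$.

\begin{lemma}\label{kernel}
The kernel of $b$ is spanned by the divisors contained in $Z$, and it contains $K_X$.
\end{lemma}

\begin{proof}
Let $B$ be in the kernel. On $X'$ the form $(\xi,\xi')\mapsto\xi.\xi'.A$ is negative definite on the orthogonal complement of $L$, which contains $B$ and the $E_i$. Subtracting a combination of the $E_i$ from $B$, we may arrange that $B.E_i.A=0$ for all $i$. Then $B^2.E_i\le0$ by the Hodge index theorem on $E_i$. Now $0=B^2.L=B^2.A+B^2.E$ forces $B=0$. This proves the first assertion.

Let $D_-\ne0$ be nef with $f^*D_-=d_2^{-1}D_-$. All eigenvalues of $f^*$ have modulus at most $d_1<d_2$. Comparing eigenvalues gives
$$K_X^2.L=K_X.D_-.L=D_-^2.L=0.$$
As $D_-.L^2>0$, it follows that $K_X.L\equiv aD_-.L$ for some $a\in\R$. Write $L=L_>+L_<$ according to the moduli of the eigenvalues. The class $D_-.L$ involves only eigenvalues of modulus less than $1$, so $K_X.L_>\equiv0$. Hence $K_X.L^2=K_X.L_<^2=0$, and so $a=0$.
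\end{proof}

\begin{lemma}\label{flatsub}
There is a non-zero subsheaf $\sE\subset\Omega^1_X$ such that $\sE|_U$ is a flat vector bundle.
\end{lemma}

\begin{proof}
Filter $\Omega^1_X$ with $L$-stable torsion free quotients $\sE_i$ of ranks $r_i$ and non-increasing slopes $t_i$. Work modulo the kernel of $b$, and give $L^\perp$ the Euclidean product $-b$. Write $c_1(\sE_i)=r_i(t_iL+w_i)$ with $w_i\in L^\perp$. Scale $D_-$ so that $D_-=L+e$ with $e\in L^\perp$ and $|e|=1$. Since $K_X^2.L=c_2(X).L=0$, the Bogomolov inequalities for the $\sE_i$ add up to
\begin{equation}\label{bog}
\sum r_i(|w_i|^2-t_i^2)\le0.
\end{equation}

There is $C$ such that $CH-c_1(\sS)$ is pseudo-effective for all subsheaves $\sS\subset\Omega^1_X$. The movable classes $(f^n)^*(D_-.L)$ tend to zero. Applying the bound to $(f^n)^*\sS$, we get $c_1(\sS).D_-.L\le0$. So the partial sums of $r_i(\langle w_i,e\rangle-t_i)$ are non-negative, and the full sum is zero by Lemma \ref{kernel}. Summation by parts gives $\sum r_it_i(\langle w_i,e\rangle-t_i)\ge0$. Together with \eqref{bog} this yields
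$$\sum r_i|w_i-t_ie|^2\le0.$$
Hence $w_i=t_ie$ for all $i$, and each Bogomolov inequality is an equality.

Let $\sE=\sE_1$. By Lemma \ref{kernel}, $c_1(\sE)$ is the sum of $r_1t_1D_-$ and a combination of divisors in $Z$. Here $t_1\ge0$, and the pseudo-effectivity of $CH-(f^{-n})^*c_1(\sE)$ for all $n$ forces $t_1=0$. As $q(X)=0$, the line bundle $\det\sE|_U$ is torsion. By Theorem \ref{ext} (1), $\sE|_U$ is projectively flat, and therefore flat.
\end{proof}

{\it Completion of the proof of Theorem \ref{thmC}.}
The core fibration of $U$ \cite{Ca11} is preserved by $f$. Its base is not a curve or a surface, by Theorem \ref{known} (3). It is not a threefold either, since a variety of log general type has finite automorphism group. So $U$ is special, and the monodromy group of $\sE|_U$ is virtually nilpotent by Theorem \ref{ext} (2).

Hence there is a finite \'etale cover $U_1\to U$ such that $b_1(U_1)>0$ or $\sE$ becomes trivial on $U_1$. We choose it to correspond to a characteristic subgroup of $\pi_1(U)$, so that $f$ lifts. In both cases $U_1$ carries a non-zero holomorphic $1$-form. Moreover, $U_1$ is the complement of a finite set in a normal compact complex space of dimension three. So this form extends to a resolution, by the theorem of van Straten--Steenbrink and Flenner (\cite{SS85}, \cite{Fl88}). An equivariant resolution $Y$ of the normalization of $X$ in $U_1$ therefore has $q(Y)>0$. \qed

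\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sD}

Let $(f,x)$ be a counterexample to KSC with $f\in\Aut(X)$. Then $d_1(f)>1$. By Theorem \ref{known} (1) and Theorem \ref{thmC}, we have $q(X)=0$ and $d_1(f)=d_2(f)$. By Theorem \ref{thmA}, $\mu_{\max}(\Omega^1_X)>0$. Theorem \ref{thmB} then gives an invertible subsheaf $M\subset\Omega^1_X$ with $K_X.\gamma\le2M.\gamma$. It is $f$-invariant by its uniqueness.

To prove $K_X.\gamma>0$, it suffices to show that $\mu_{\min}(\Omega^1_X)\ge0$. Suppose not. Then the maximal destabilizing subsheaf $\sG\subset T_X$ has positive slope. It has rank one or two, because $\mu_{\max}(\Omega^1_X)>0$. By \cite[Theorem 1.1]{CP19}, $\sG$ is a foliation with algebraic leaves.

If $\rk\sG=1$, then $f$ induces an automorphism of the surface in the Chow variety which parametrizes the leaves. So KSC holds by Theorem \ref{known} (4), a contradiction.

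If $\rk\sG=2$, then after an equivariant blow up $\sG$ comes from a fibration $\pi:X\to B$ over a curve. Its canonical class is $K_\sG=K_{X/B}-R$, where $R$ is the ramification divisor. The class of a general fiber $X_b$ is invariant and has square zero, so $X_b.\gamma>0$ by Lemma \ref{hodge} (1). Thus $D|_{X_b}$ is nef and big, and $K_{X_b}+sD|_{X_b}$ is big for some $s$. By the semi-positivity theorem \cite[Theorem 3.4]{CP19}, the class $K_\sG+sD+A$ is then pseudo-effective for every ample class $A$ with $sD+A$ rational. Intersecting with $\gamma$ and letting $A\to0$ gives $\deg\sG\le0$, again a contradiction.

Hence $f$ is of Pfaff type. The two height estimates follow from Lemma \ref{linear}, applied to $K_X-\epsilon H$ with $\epsilon$ small. This proves Theorem \ref{main}.

For Corollary \ref{cor}, \cite{MZ23} reduces us to automorphisms. If $-K_X$ is pseudo-effective, then $K_X.\gamma\le0$, so no automorphism is of Pfaff type. This gives (1). The orbit of a counterexample is Zariski dense and is defined over one number field, so its heights tend to infinity. The last estimate of Theorem \ref{main} then contradicts Vojta's conjecture. This gives (2). \qed

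\begin{thebibliography}{ELMNP09}

\bibitem[BGT10]{BGT10} J. P. Bell, D. Ghioca, T. J. Tucker, {\it The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. {\bf 132} (2010) 1655--1675.

\bibitem[CDY25]{CDY25} B. Cadorel, Y. Deng, K. Yamanoi, {\it Hyperbolicity and fundamental groups of complex quasi-projective varieties (III): applications}, arXiv:2512.20360.

\bibitem[Ca11]{Ca11} F. Campana, {\it Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu {\bf 10} (2011) 809--934.

\bibitem[CP19]{CP19} F. Campana, M. P\u aun, {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES {\bf 129} (2019) 1--49.

\bibitem[CLO22]{CLO22} J. A. Chen, H.-Y. Lin, K. Oguiso, {\it On the Kawaguchi--Silverman Conjecture for birational automorphisms of irregular varieties}, arXiv:2204.09845.

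\bibitem[DN11]{DN11} T.-C. Dinh, V.-A. Nguy\^en, {\it Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. {\bf 86} (2011) 817--840.

\bibitem[DS05]{DS05} T.-C. Dinh, N. Sibony, {\it Green currents for holomorphic automorphisms of compact K\"ahler manifolds}, J. Amer. Math. Soc. {\bf 18} (2005) 291--312.

\bibitem[ELMNP09]{ELMNP09} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, {\it Restricted volumes and base loci of linear series}, Amer. J. Math. {\bf 131} (2009) 607--651.

\bibitem[Fl88]{Fl88} H. Flenner, {\it Extendability of differential forms on non-isolated singularities}, Invent. Math. {\bf 94} (1988) 317--326.

\bibitem[GKP16]{GKP16} D. Greb, S. Kebekus, T. Peternell, {\it Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016) 536--570.

\bibitem[Ji25]{Ji25} S. Jinnouchi, {\it Slope stable sheaves and Hermitian-Einstein metrics on normal varieties with big cohomology classes}, arXiv:2501.04910.

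\bibitem[Ji26]{Ji26} S. Jinnouchi, {\it The Kobayashi-Hitchin correspondence for nef and big classes}, arXiv:2603.10312.

\bibitem[Ka08]{Ka08} S. Kawaguchi, {\it Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint}, Amer. J. Math. {\bf 130} (2008) 159--186.

\bibitem[KS16a]{KS16a} S. Kawaguchi, J. H. Silverman, {\it Dynamical canonical heights for Jordan blocks, arithmetic degrees of orbits, and nef canonical heights on abelian varieties}, Trans. Amer. Math. Soc. {\bf 368} (2016) 5009--5035.

\bibitem[KS16b]{KS16b} S. Kawaguchi, J. H. Silverman, {\it On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties}, J. Reine Angew. Math. {\bf 713} (2016) 21--48.

\bibitem[Le18]{Le18} J. Lesieutre, {\it Some constraints on positive entropy automorphisms of smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 51} (2018) 1507--1547.

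\bibitem[LS21]{LS21} J. Lesieutre, M. Satriano, {\it Canonical heights on hyper-K\"ahler varieties and the Kawaguchi--Silverman conjecture}, Int. Math. Res. Not. (2021) 7677--7714.

\bibitem[MZ23]{MZ23} S. Meng, D.-Q. Zhang, {\it Structures theorems and applications of non-isomorphic surjective endomorphisms of smooth projective threefolds}, arXiv:2309.07005.

\bibitem[NZ10]{NZ10} N. Nakayama, D.-Q. Zhang, {\it Polarized endomorphisms of complex normal varieties}, Math. Ann. {\bf 346} (2010) 991--1018.

\bibitem[Og24]{Og24} K. Oguiso, {\it Endomorphisms of a variety of Ueno type and Kawaguchi-Silverman Conjecture}, arXiv:2401.04386.

\bibitem[Si88]{Si88} C. T. Simpson, {\it Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. {\bf 1} (1988) 867--918.

\bibitem[SXY25]{SXY25} J. Song, J. Xie, S. Yang, {\it Arithmetic degrees are cohomological Lyapunov multipliers}, arXiv:2507.17643.

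\bibitem[SS85]{SS85} D. van Straten, J. Steenbrink, {\it Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg {\bf 55} (1985) 97--110.

\bibitem[Tr14]{Tr14} T. T. Truong, {\it The simplicity of the first spectral radius of a meromorphic map}, Michigan Math. J. {\bf 63} (2014) 623--633.

\bibitem[UY86]{UY86} K. Uhlenbeck, S.-T. Yau, {\it On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. {\bf 39} (1986) S257--S293.

\bibitem[Vo87]{Vo87} P. Vojta, {\it Diophantine approximations and value distribution theory}, Lecture Notes in Math. {\bf 1239}, Springer, 1987.

\end{thebibliography}
\end{document}
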